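\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\td{\operatorname{td}}

\begin{document}

\title{Maximal torus symmetry in a complex cobordism class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the largest rank of a torus that acts effectively on a connected representative of every complex cobordism class of complex dimension $n$. It is $n-1$ for almost complex manifolds when $n\ge 2$, and $n-2$ for smooth projective varieties when $n\ge 3$. We show that a class has a positive multiple represented by an almost complex torus manifold if and only if the coefficients of its $\chi_y$ genus alternate strictly in sign, starting with a positive one. We describe all homogeneous linear inequalities among the Chern numbers of such manifolds. When the Todd genus is negative and $n\ge3$, we construct projective representatives with an action of rank $n-1$.
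\end{abstract}

\maketitle

\section{Introduction}

A torus acting effectively on a connected manifold of dimension $2n$ with a nonzero Chern number has rank at most $n$. Buchstaber, Panov and Ray \cite{BR,BPR} showed that for $n\ge2$ this bound is attained in every complex cobordism class, by a quasitoric manifold with a stable complex structure. Much less is known for unstable structures. In 1958 Hirzebruch \cite{Hi} asked which classes contain a connected smooth projective variety; see \cite{BV} for a discussion. Milnor found disconnected algebraic representatives of all classes (see \cite{St}), and Geiges \cite{Ge} found connected almost complex ones for $n\ge2$. The version of this problem with torus symmetry has been studied from both ends. For rank $n$, Masuda \cite{Mas} treated almost complex manifolds with $n=2$, and Wilfong \cite{W} treated projective toric varieties with $n\le3$ and, in part, $n=4$. For general $n\ge 3$, Kustarev \cite{K2} proved that every class contains a connected almost complex manifold with an action of rank two. In this article we find the largest rank that can be had in every class, for almost complex manifolds and for projective varieties.

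Our starting point is the work of Poddar and Sarkar \cite{PS} on polytopes with holes. They glue torus manifolds along deleted neighborhoods of principal orbits. Unlike the connected sum at a fixed point, this fiber sum keeps the invariant almost complex structure, and each hole makes its own additive contribution to the Chern numbers. Hence the classes with a connected representative of a given rank form a semigroup (Lemma \ref{sum}). Our problem then comes down to finding the linear inequalities that this semigroup satisfies.

For almost complex torus manifolds, the only such inequalities are the sign conditions on the coefficients of the $\chi_y$ genus (Theorem \ref{ineq}). The proof needs torus manifolds in which almost every fixed point is a source or a sink, and we construct these in Lemma \ref{honey}. As a result we describe, up to positive multiples, all classes that admit rank $n$ (Theorem \ref{rankn}). We then show that every class admits rank $n-1$ (Theorem \ref{rankn1}). This replaces the rank two of \cite{K2} by the optimal value.

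In section \ref{proj} we use an algebraic kind of hole, namely a toric modification supported over a point. For $n\ge3$, every class contains a connected smooth projective variety with an action of rank $n-2$, and of rank $n-1$ if its Todd genus is negative (Theorem \ref{projthm}). This statement contains the existence of connected projective representatives for $n\ge3$, but our subject is the rank. Neither rank can be raised, and the condition on the Todd genus cannot be relaxed (Lemma \ref{sharp}).

Modifications over a point were used by Johnston \cite{Jo} and by Solomadin and Ustinovskiy \cite{SU} to adjust a single Chern number, the Milnor number. Here we have to control all Chern numbers at once. The calculations needed for this are in section \ref{calc}. They give a one-sided, toric counterpart of Kotschick's theorem \cite{Ko} that the combinations of Chern numbers bounded in terms of Betti numbers are those coming from the $\chi_y$ genus.

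\section{Gluing constructions}

\subsection{Conventions}
We write $\Omega_n$ for the complex cobordism group in real dimension $2n$, and $\Omega=\bigoplus\Omega_n$. Each $\Omega_n$ is a lattice whose elements are determined by their Chern numbers \cite{St}. Manifolds representing cobordism classes are smooth and closed. Torus actions on them preserve the given structure and are effective on each component. A \emph{toric variety} is smooth and projective unless we say otherwise. We use the theorem of \cite{SU} that $\Omega$ has polynomial generators which are toric varieties. In particular, toric varieties span each $\Omega_n$ over $\ZZ$.

\begin{defn}
An almost complex torus manifold is a connected almost complex manifold of dimension $2n$ with an action of the compact torus $\TT^n$ that has a fixed point.
\end{defn}

Both gluings below use the same neck. Let $W$ be a Euclidean space. Choose an $O(W)$-invariant hypersurface $N\subset W\oplus\RR$, equivariantly diffeomorphic to $S(W)\times\RR$, which coincides with $W\times\{\pm1\}$ over $|w|\ge1$. Thus $N$ consists of two punctured parallel hyperplanes joined by a tube. It has a unit normal field $\nu$ that equals $(0,1)$ on the upper end and $(0,-1)$ on the lower end. Define a trivialization
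\begin{equation}\label{theta}
\theta\colon TN\oplus\RR\to W\oplus\RR,\qquad \theta(y,s)=y+s\nu .
\end{equation}
On the two ends it is the constant map $(y,s)\mapsto(y,\pm s)$.

\subsection{Fiber sum}

\begin{lemma}\label{sum}
Let $n\ge2$ and $1\le k\le n$. Let $M_+$ and $M_-$ be connected almost complex $\TT^k$-manifolds of dimension $2n$. Then the class $[M_+]+[M_-]$ contains a connected almost complex $\TT^k$-manifold whose fixed set is the disjoint union of those of $M_+$ and $M_-$.
\end{lemma}

\begin{proof}
Take $W=\RR^{2n-k}$ and write the Lie algebra of $\TT^k$ as $\mathfrak t=\mathfrak t'\oplus\RR$. Using the last summand in \eqref{theta}, we obtain an invariant trivialization of the tangent bundle of $\TT^k\times N$ with fiber $\mathfrak t\oplus W$. Pull back a constant complex structure by it. On the two ends, which are open subsets of $\TT^k\times W$, the result is given by constant complex structures $J_+$ and $J_-$ on $\mathfrak t\oplus W$.

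The principal orbits of $M_\pm$ are free, so they have invariant neighborhoods $\TT^k\times W$. On such a neighborhood the almost complex structure is a map from $W$ to the space of complex structures on $\mathfrak t\oplus W$. That space has two path components, distinguished by orientation. After reflecting $W$ if necessary, the map takes values in the component of $J_\pm$. By a compactly supported homotopy we make it equal to $J_\pm$ over $|w|\le2$.

Delete $\TT^k\times\{|w|\le1\}$ from both manifolds, and glue in the part of $\TT^k\times N$ over $|w|<2$. The actions and almost complex structures match. The result is connected since $\dim W\ge2$.

Choose complex connections on $TM_\pm$ that are trivial over $|w|<2$. They extend over the neck by the trivial connection. The Chern forms of positive degree vanish on the deleted and inserted pieces, so the Chern numbers add.
\end{proof}

\begin{remark}
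For quasitoric summands this is the construction of \cite{PS}; see also \cite{GK}. Sums along free orbits of smaller tori go back to Kustarev, see \cite{K2}.
\end{remark}

\subsection{Cancellation of fixed points}
A stably complex $\TT^k$-manifold is a $\TT^k$-manifold $M$ with an invariant complex structure on $TM\oplus\RR^{2l}$, the action on $\RR^{2l}$ being trivial. At an isolated fixed point $x$, both $T_xM$ and $\RR^{2l}$ are complex subspaces. The \emph{sign} of $x$ is $+1$ if the complex orientation of $\RR^{2l}$ is the standard one, and $-1$ otherwise. Adding a copy of $\RR^2$ with the conjugate complex structure gives a stably complex manifold $-M$. It has class $-[M]$, the same complex tangent representations, and the opposite signs.

\begin{lemma}\label{cancel}
Suppose that two isolated fixed points of a stably complex $\TT^k$-manifold have isomorphic complex tangent representations and opposite signs. Then they can be removed without changing the cobordism class or the structure near the other fixed points.
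\end{lemma}

\begin{proof}
Let $(W,J_W)$ be the common representation, and let $J_0$ be the standard structure on $\RR^{2l}$. By \eqref{theta}, $TN\oplus\RR^{2l}$ is equivariantly trivial with fiber $W\oplus\RR^{2l}$. Pull back $J_W\oplus J_0$. On the two ends we get $J_W\oplus J_0$ and $J_W\oplus J_0'$, where $J_0'$ induces the nonstandard orientation.

In a linear chart at either fixed point, the given structure can be made constant by radial retraction. Its component on $\RR^{2l}$ can then be deformed to $J_0$ or $J_0'$, according to the sign. Now glue in $N$, which has no fixed points. The Chern numbers are unchanged, by the argument of Lemma \ref{sum}.
\end{proof}

\begin{lemma}\label{destab}
Let $M$ be a stably complex $\TT^k$-manifold with finitely many fixed points, all of sign $+1$. Then $M$ has an invariant almost complex structure in the same cobordism class.
\end{lemma}

\begin{proof}
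We show how to lower $l$ by one. Choose an invariant metric on $M$. By polar decomposition we may assume that the structure $J$ on $E=TM\oplus\RR^{2l}$ is orthogonal. Let $e,e'$ be the last two standard sections of $\RR^{2l}$. Then $Je$ and $e'$ are invariant sections of the unit sphere bundle of $e^\perp$. We construct an invariant homotopy between them, cell by cell, over an equivariant CW structure on $M$ \cite{Il}.

Consider a cell $(\TT^k/G)\times D^j$. It lies in a component of $M^G$, say of dimension $d$. The obstruction to extending the homotopy over it lies in $\pi_j(S^{d+2l-2})$. If $G\ne\TT^k$, then $j<j+\dim(\TT^k/G)\le d$ and the obstruction vanishes. If $G=\TT^k$, then $j=d=0$. In this case the sphere is connected for $l\ge2$, while for $l=1$ the sign condition says that $Je=e'$ at the fixed point.

Let $s_\tau$ be a smooth invariant homotopy from $Je$ to $e'$. Solve $\dot A=(\dot s s^{t}-s\dot s^{t})A$ with $A_0=\mathrm{id}$. This gives equivariant orthogonal automorphisms $A_\tau$ of $E$ with $A_\tau e=e$ and $A_\tau Je=s_\tau$. The structure $A_1JA_1^{-1}$ is homotopic to $J$ and sends $e$ to $e'$. It therefore restricts to $TM\oplus\RR^{2l-2}$, with the same orientation, Chern classes and signs.
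\end{proof}

\begin{remark}
For quasitoric manifolds Lemma \ref{destab} is due to Kustarev \cite{K1}. The proof is an equivariant form of the classical obstruction argument, compare \cite{Th}.
\end{remark}

\section{Calculations in the cobordism ring}\label{calc}

\subsection{The $\chi_y$ genus}
For $a\in\Omega_n$ put
\begin{equation}
h(a)=\chi_{-t}(a)=\sum_{p=0}^n h_p(a)\,t^p .
\end{equation}
This is a ring homomorphism with $h_p=h_{n-p}$, and $h_0$ is the Todd genus $\td$. Let $I_n\subset\Omega_n$ be the kernel of $\td$. We have $h(\CP^n)=1+t+\dots+t^n$, and $h(C)=(1-g)(1+t)$ for a curve $C$ of genus $g$. Blowing up a smooth subvariety $Z$ of codimension $r$ changes $h$ by
\begin{equation}\label{hblow}
(t+\dots+t^{r-1})\,h(Z).
\end{equation}
In particular, for each $m\ge1$ there is a toric surface $S_m$ with $h(S_m)=1+mt+t^2$.

The polynomials $(1+t)^{n-2j}(1+t+t^2)^j$ are values of $h$, and they vanish to different orders at $t=-1$. Hence $h_0,\dots,h_{\lfloor n/2\rfloor}$ are linearly independent on $\Omega_n$.

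If a circle acts on an almost complex manifold $M$ with isolated fixed points, then $h_p(M)$ is the number of fixed points with exactly $p$ negative weights \cite{HT}.

\subsection{Blow-up in codimension two}
Let $q(u)=u^{-1}(1+q_1u+q_2u^2+\cdots)$, where $q_i$ is an indeterminate of degree $i$. If $X$ has Chern roots $x_i$, put $Q(X)=\prod x_iq(x_i)$. We identify $\Omega\otimes\QQ$ with $\QQ[q_1,q_2,\dots]$ by $[X]=\int_XQ(X)$. Then $f=1/q$ is the exponential of the formal group law
\[
F(x,z)=x+z+\sum_{i,j\ge1}a_{ij}x^iz^j
\]
of complex cobordism (see \cite{BV}). By Quillen's theorem \cite{Q}, the $a_{ij}$ generate the ring $\Omega$. Also $\td(a_{11})=-1$.

Suppose that a smooth subvariety $Z$ of a smooth projective variety has normal bundle $L_1\oplus L_2$, a sum of line bundles. The change of cobordism class under the blow-up along $Z$ depends only on $Z$ and this bundle (\cite{Hit}, see also \cite{SU}). We denote it by $\Delta(Z;L_1,L_2)$.

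\begin{lemma}\label{blow}
We have $\Delta(Z;L_1,L_2)=\int_ZQ(Z)\,\Phi(c_1(L_1),c_1(L_2))$, where $\Phi$ is the power series
\begin{equation}\label{phi}
\Phi(u,v)=q(u)q(v-u)+q(v)q(u-v)-q(u)q(v).
\end{equation}
\end{lemma}

\begin{proof}
We may take $\PP(L_1\oplus L_2\oplus\OO)$ as the ambient variety. It and its blow-up are bundles over $Z$ with structure group $\TT^2$. The fibers are $\CP^2$ and its blow-up at a fixed point with weights $(u,v)$. The blow-up replaces that point by two fixed points with weights $(u,v-u)$ and $(v,u-v)$. By the localization formula, the equivariant integrals of $Q$ over the two fibers differ by $\Phi(u,v)$. So $\Phi$ is a power series, and integration along the fibers gives the result.
\end{proof}

Letting $v\to0$ in \eqref{phi}, we find
\begin{equation}\label{psi}
\Phi(u,0)=q(u)q(-u)-q'(u)=\sum_{m\ge2}\psi_mu^{m-2},
\end{equation}
where $\psi_m$ equals $-(m+(-1)^m)q_m$ plus a polynomial in $q_1,\dots,q_{m-1}$.

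\begin{lemma}\label{gen}
For $n\ge 2$, the classes $\Delta(Z;L_1,L_2)$ with $Z$ toric of dimension $n-2$ span $I_n$ over $\ZZ$.
\end{lemma}

\begin{proof}
Let $B\subset\Omega$ be the span of these classes over all $n$. By \eqref{hblow}, $\td$ vanishes on $B$. Since toric varieties span $\Omega$, and $Z$ may be multiplied by any of them, $B$ is an ideal.

Write $\Phi(u,v)=\sum\Phi_{ij}f(u)^if(v)^j$. For $Z=\CP^i\times\CP^j$ with its two hyperplane bundles, Lemma \ref{blow} gives
\[
\Delta(Z;L_1,L_2)=\sum_{i'\le i,\ j'\le j}\Phi_{i'j'}\,[\CP^{i-i'}]\,[\CP^{j-j'}].
\]
By induction on $i+j$, every $\Phi_{ij}$ lies in $B$.

Put $x=f(u)$ and $z=f(v-u)$. Then $f(v)=F(x,z)$, and $f(u-v)$ is the formal inverse $\iota(z)$. Multiplying \eqref{phi} by $xzF(x,z)$ gives
\[
F(x,z)-z+x\,\frac{z}{\iota(z)}=xzF(x,z)\sum\Phi_{ij}\,x^iF(x,z)^j .
\]
So, modulo $B$, the series $F$ has degree at most one in $x$. By symmetry the same holds for $z$. Thus every $a_{ij}$ other than $a_{11}$ lies in $B$, and $\Omega_n=\ZZ a_{11}^n+(B\cap\Omega_n)$. As $\td(a_{11}^n)\ne0$, we get $B\cap\Omega_n=I_n$.
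\end{proof}

\begin{remark}
Levine and Morel \cite{LM} showed that the kernel of the Todd genus is generated by differences of birational varieties. Lemma \ref{gen} is the form of that statement which we need.
\end{remark}

By a \emph{functional} we mean an additive map to $\RR$.

\begin{lemma}\label{rigid}
Let $n\ge3$ and let $\varphi$ be a functional on $\Omega_n$. Suppose that for each toric variety $Z$ of dimension $n-2$, the number $\varphi(\Delta(Z;L,\OO))$ is independent of $L$. Then $\varphi$ is a linear combination of the $h_p$.
\end{lemma}

\begin{proof}
Let $1\le k\le n-2$, and let $Y$ be a product of projective spaces of total dimension $n-2-k$. Take $Z=Y\times(\CP^1)^k$, and let $L$ be the pullback of $\OO(s,\dots,s)$ from $(\CP^1)^k$. By Lemma \ref{blow} and \eqref{psi}, $\Delta(Z;L,\OO)$ is a polynomial in $s$ in which $s^k$ has coefficient $k!\,\psi_{k+2}[Y]$. Hence $\varphi(\psi_{k+2}[Y])=0$. Products of projective spaces span $\Omega\otimes\QQ$, so $\varphi$ vanishes on the degree $n$ part of the ideal $(\psi_3,\psi_4,\dots)$.

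The quotient by this ideal is generated by $q_1$ and $q_2$. Its degree $n$ part therefore has dimension at most $\lfloor n/2\rfloor+1$. By \eqref{hblow}, each $h_p$ satisfies the hypothesis of the lemma, so it too descends to the quotient. The functionals $h_0,\dots,h_{\lfloor n/2\rfloor}$ are independent, so they span the dual space.
\end{proof}

\subsection{One-sided bounds}

\begin{defn}
A line bundle on a toric variety is called negative if it has the form $\OO(-\sum b_\rho D_\rho)$, where $D_\rho$ runs over all invariant prime divisors and every $b_\rho$ is a positive integer.
\end{defn}

The dual of such a bundle need not be nef, and this matters in part (2) below. Let $R(c,l)$ be a real polynomial in $c_1,\dots,c_d$ and $l$, homogeneous of degree $d$, where $\deg c_i=i$ and $\deg l=1$. If $L$ is a line bundle on a variety $Z$ of dimension $d$, write $R[Z,L]=\int_ZR(c(Z),c_1(L))$.

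\begin{lemma}\label{sign}
The polynomial $R$ does not involve $l$ if either of the following holds.
\begin{enumerate}
\item $R[Z,L]\ge0$ for all toric $Z$ and all $L$.
\item $d\ge2$, and $R[Z,L]\ge0$ for all toric $Z$ and all negative $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the term of highest degree in $l$ is $l^kR_k(c)$, with $k\ge1$ and $R_k\ne0$.

Assume (1). Choose a product $Y$ of projective spaces, of dimension $d-k$, on which the Chern number $R_k[Y]$ is nonzero. Take $Z=Y\times(\CP^1)^k$, and let $L$ be the pullback of $\OO(\pm s,s,\dots,s)$. Then $R[Z,L]$ is a polynomial in $s$ with leading term $\pm k!\,R_k[Y]s^k$. For one of the two signs it is negative when $s$ is large, a contradiction.

Assume (2). Take $L=\OO(-sD)$ with $D=\sum b_\rho D_\rho$, and let $s\to\infty$. We get
\begin{equation}\label{lead}
(-1)^k\int_ZD^kR_k(c(Z))\ge0
\end{equation}
whenever all $b_\rho$ are positive integers. By homogeneity and continuity, \eqref{lead} holds whenever all $b_\rho\ge0$.

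Let $K$ be any line bundle on a toric variety $Y$ of dimension $d-1$. Take $Z=\PP(K\oplus\OO)$, and let $D$ be the invariant section with normal bundle $K$. Since $c(Z)|_D=c(Y)(1+c_1(K))$, inequality \eqref{lead} says that the polynomial
\[
(-1)^k\,l^{k-1}R_k\big(c\cdot(1+l)\big)
\]
satisfies (1) in dimension $d-1$. So this polynomial does not involve $l$. If $k\ge2$ it is divisible by $l$, hence zero, and $R_k=0$.

If $k=1$, then $R_1(c\cdot(1+l))=R_1(c)$. Express $R_1$ in the first $d-1$ power sums of the Chern roots. It is then invariant under translation by $(l,l^2,\dots,l^{d-1})$ for every real $l$. These vectors span $\RR^{d-1}$, so the polynomial $R_1$ is constant. It is homogeneous of degree $d-1\ge1$, so $R_1=0$. Both cases contradict the choice of $k$.
\end{proof}

\subsection{Semigroups}
We record a standard fact.

\begin{lemma}\label{semi}
Let $\mathcal S$ be a subsemigroup of a nonzero lattice $\Lambda$ that generates $\Lambda$ as a group. Let $\mathcal S^*$ be the set of nonzero functionals on $\Lambda$ that are nonnegative on $\mathcal S$.
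\begin{enumerate}
\item If $a\in\Lambda$ and $\varphi(a)>0$ for all $\varphi\in\mathcal S^*$, then $ma\in\mathcal S$ for all large $m$.
\item If $\mathcal S^*$ is empty, then $\mathcal S=\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the point $a$ is interior to the convex cone spanned by $\mathcal S$. Choose elements $s_i\in\mathcal S$, finite in number, that generate $\Lambda$. Then $a-\epsilon\sum s_i$ lies in the cone for small $\epsilon>0$. After enlarging the list we have $a=\sum\lambda_is_i$ with all $\lambda_i>0$, and the $\lambda_i$ may be taken rational. Let $d$ be a common denominator. We also have $a=\sum z_is_i$ with $z_i\in\ZZ$. If $m=jd+r$ with $0\le r<d$, then $ma=\sum(jd\lambda_i+rz_i)s_i$. These coefficients are positive integers for large $j$.

In (2), part (1) applies to both $a$ and $-a$ for every $a$. So $a=(m+1)a+m(-a)$ lies in $\mathcal S$.
\end{proof}

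\section{Almost complex representatives}

Throughout this section $n\ge2$. We first construct a family of torus manifolds, then use it to find all linear inequalities, and finally treat the ranks $n$ and $n-1$.

\subsection{Torus manifolds with large Todd genus}

\begin{lemma}\label{honey}
Let $\alpha_r=\binom{r+n-1}{n-1}$. For each $r\ge0$ there is an almost complex torus manifold $M_{n,r}$ of dimension $2n$ with
\begin{equation}\label{hM}
h(M_{n,r})=\alpha_{r+1}(1+t^n)+(\alpha_{r+1}-\alpha_r)(t+\dots+t^{n-1}).
\end{equation}
In particular, $h(M_{n,r})/\alpha_{r+1}\to1+t^n$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be the standard basis of $\ZZ^n$ and put $o=e_1+\dots+e_n$. For $j\ge0$ define
\[
v_{i,j}=e_i-2j\,o\quad(i<n),\qquad v_{n,j}=e_n+2(r-j)\,o .
\]
Let $A_r$ be the set of $k=(k_1,\dots,k_n)\in\ZZ_{\ge0}^n$ with $\sum k_i=r$. It has $\alpha_r$ elements. We have
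\begin{equation}\label{rel}
\sum_{i=1}^nv_{i,k_i}=\begin{cases}\ \ o&\text{if }k\in A_r,\\-o&\text{if }k\in A_{r+1}.\end{cases}
\end{equation}
For any $k$ and any $j\in\{1,\dots,n\}$, the vector $o$ and the vectors $v_{i,k_i}$ with $i\ne j$ form a basis of $\ZZ^n$. Let $\sigma_{k,j}$ be the cone they span. It does not depend on $k_j$.

For $k\in A_{r+1}$, relation \eqref{rel} shows that $o,v_{1,k_1},\dots,v_{n,k_n}$ generate the rays of the fan of a copy $P_k$ of $\CP^n$. This fan contains $\sigma_{k,1},\dots,\sigma_{k,n}$.

For $k\in A_r$, relation \eqref{rel} shows that the $v_{i,k_i}$ form a basis. Let $X_k$ be a toric variety whose fan contains the cone they span, and let $\widetilde X_k$ be its blow-up at the corresponding fixed point. Again by \eqref{rel}, the new maximal cones of $\widetilde X_k$ are $\sigma_{k,1},\dots,\sigma_{k,n}$.

Consider the stably complex $\TT^n$-manifold
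\[
\coprod_{k\in A_{r+1}}P_k\ \sqcup\ \coprod_{k\in A_r}\big(X_k\sqcup(-\widetilde X_k)\big).
\]
Its fixed points of sign $-1$ are those of the manifolds $-\widetilde X_k$. The weights at a fixed point are the basis dual to the generators of its cone, so they depend only on the cone. Pair each old fixed point of $-\widetilde X_k$ with the same point of $X_k$. Pair the new fixed point $\sigma_{k,j}$ with the fixed point $\sigma_{k+e_j,j}=\sigma_{k,j}$ of $P_{k+e_j}$. No point is used twice, because $(k,j)\mapsto(k+e_j,j)$ is injective.

Remove all these pairs by Lemma \ref{cancel}. The remaining fixed points have sign $+1$, and one of them comes from each $X_k$. Lemma \ref{destab} gives an invariant almost complex structure, and Lemma \ref{sum} joins the components. By \eqref{hblow}, the resulting manifold has
\[
h=\alpha_{r+1}(1+t+\dots+t^n)-\alpha_r(t+\dots+t^{n-1}).
\]
This is \eqref{hM}. The last assertion holds since $\alpha_r/\alpha_{r+1}=(r+1)/(r+n)$.
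\end{proof}

\begin{remark}
The manifold $M_{2,0}$ has $c_1^2=19$ and $c_2=5$. These are the Chern numbers of the connected sum of three copies of $\CP^2$ that is used in \cite{PS}.
\end{remark}

\subsection{Actions of rank $n$}

\begin{theorem}\label{ineq}
A functional $\varphi$ on $\Omega_n$ is nonnegative on all almost complex torus manifolds if and only if $\varphi=\sum_{p\le n/2}\lambda_ph_p$ with all $\lambda_p\ge0$.
\end{theorem}

\begin{proof}
A generic circle in $\TT^n$ has isolated fixed points, so each $h_p$ is nonnegative on these manifolds.

Conversely, let $\varphi$ be nonnegative on them. We first show that $\varphi$ is a linear combination of the $h_p$. For $n=2$ this holds because $\Omega_2$ has rank two. For $n\ge3$, let $L$ be a line bundle on a toric variety $Z$ of dimension $n-2$. The toric variety $X=\PP(L\oplus\OO)\times\CP^1$ contains an invariant copy of $Z$ with normal bundle $L\oplus\OO$. Its blow-up $\widetilde X$ along $Z$ is toric as well.

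By integration along the fibers over $Z$, both $\varphi(X)$ and $\varphi(\widetilde X)$ have the form $R[Z,L]$, with polynomials $R$ that do not depend on $(Z,L)$. Both numbers are nonnegative for all $(Z,L)$. By Lemma \ref{sign}(1) they are independent of $L$. So is their difference $\varphi(\Delta(Z;L,\OO))$, and Lemma \ref{rigid} applies.

Write $\varphi=\sum_{p\le n/2}\lambda_ph_p$ and fix $p\le n/2$. Put $d=n-2p$. Consider the almost complex torus manifold $(S_m)^p\times M$, where $M=M_{d,m}$ if $d\ge2$, and $M=\CP^d$ if $d\le1$. Let $m\to\infty$. By Lemma \ref{honey}, a positive multiple of its polynomial $h$ tends to $t^p+t^{n-p}$ if $d>0$, and to $t^p$ if $d=0$. Hence $\lambda_p\ge0$.
\end{proof}

\begin{theorem}\label{rankn}
For a nonzero class $a\in\Omega_n$ with $n\ge2$, the following are equivalent.
\begin{enumerate}
\item Some positive multiple of $a$ contains a connected almost complex manifold with an effective $\TT^n$ action.
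\item Every sufficiently large multiple of $a$ contains an almost complex torus manifold.
\item $h_p(a)>0$ for all $0\le p\le n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1). A manifold as in (1) has a nonzero Chern number, so it has a fixed point by localization. The action is effective, so the $n$ weights at any fixed point are linearly independent. In particular the fixed points are isolated. For each $p$ we can therefore choose a generic circle having exactly $p$ negative weights at a given fixed point. This proves (3).

By Lemma \ref{sum}, the classes of almost complex torus manifolds form a semigroup. It generates $\Omega_n$, since it contains the toric varieties. Now (3) implies (2) by Theorem \ref{ineq} and Lemma \ref{semi}(1).
\end{proof}

\begin{remark}
The necessity of (3) is due to Jang \cite{J1}, and for $n=2$ see \cite{Mas}. Multiples cannot be avoided when $n\ge3$. Indeed, an almost complex torus manifold with Euler characteristic $n+1$ is cobordant to $\CP^n$ \cite{J2}, whereas $h$ has a nonzero kernel on $\Omega_n$.
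\end{remark}

\subsection{Actions of rank $n-1$}

\begin{theorem}\label{rankn1}
For $n\ge2$, every class in $\Omega_n$ contains a connected almost complex manifold with an effective $\TT^{n-1}$ action. The rank $n-1$ cannot be increased.
\end{theorem}

\begin{proof}
By Lemma \ref{sum}, the classes with such a representative form a semigroup $\mathcal S$. Restricting actions to a subtorus, we see that $\mathcal S$ contains all almost complex torus manifolds. In particular it generates $\Omega_n$. If $C$ is a curve of genus two, then $\mathcal S$ also contains $C\times(\CP^1)^{n-1}$, for which $h=-(1+t)^n$.

Let $\varphi$ be nonnegative on $\mathcal S$. By Theorem \ref{ineq}, $\varphi=\sum\lambda_ph_p$ with all $\lambda_p\ge0$. Evaluating on $C\times(\CP^1)^{n-1}$ gives $\sum\lambda_p\binom np\le0$, so $\varphi=0$. By Lemma \ref{semi}(2), $\mathcal S=\Omega_n$.

By Theorem \ref{rankn}, the class $-[\CP^n]$ admits no action of rank $n$.
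\end{proof}

\section{Projective representatives}\label{proj}

The fiber sum of Lemma \ref{sum} does not preserve integrability. In this section we obtain additivity from holes of a different kind, placed in distinct fibers of a product over a curve.

\subsection{Algebraic holes}

\begin{defn}
A hole of dimension $m\ge2$ is a smooth noncomplete toric variety $H$ with a projective toric morphism to $\CC^m$ that is an isomorphism over $\CC^m-\{0\}$.
\end{defn}

Let an algebraic torus $T$ act on a connected smooth projective variety $X$ of dimension $m$. A \emph{chart} at a fixed point $x$ is an \'etale map $U\to\CC^m$ from an invariant Zariski open set, equivariant for some diagonal action of $T$ on $\CC^m$, such that $x$ is the only point over $0$. To \emph{insert} a hole $H$ at $x$, we glue $X-\{x\}$ to $U\times_{\CC^m}H$. Call the result $X_H$.

\begin{lemma}\label{insert}
The variety $X_H$ is connected, smooth and projective. The action of $T$ lifts to it and has a fixed point with a chart. The class $\delta(H)=[X_H]-[X]$ depends only on $H$ and lies in $I_m$.
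\end{lemma}

\begin{proof}
Smoothness, connectedness and the lifting of the action follow from the construction. Each affine chart $\CC^m\subset H$ pulls back to a chart of $X_H$.

Take an invariant divisor on $H$ that is ample over $\CC^m$. After we subtract the divisor of a Laurent monomial, it is supported over $0$. It then defines a divisor on $X_H$ that is ample over $X$. So $X_H$ is projective.

Choose a Hermitian metric on $X$ that is standard in the chart near $x$. Choose one on $X_H$ that agrees with it outside the preimage of a smaller ball. The Chern forms differ only over that ball, so the change in the Chern numbers can be computed on $H$. Finally, $\td=\chi(\OO)$ is a birational invariant.
\end{proof}

\begin{lemma}\label{cut}
Let $Z_1,\dots,Z_r$ be toric varieties of positive dimension. Let $E_j$ be a nonempty direct sum of negative line bundles on $Z_j$, with $\dim Z_j+\operatorname{rank}E_j=m$. Then some hole of dimension $m$ contains, for every $j$, an invariant copy of $Z_j$ lying over $0$ with normal bundle $E_j$.
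\end{lemma}

\begin{proof}
First consider one pair $(Z,E)$ with $E=\bigoplus_i\OO(-\sum_\rho b_{i\rho}D_\rho)$. Let $\langle y,u_\rho\rangle\ge\beta_\rho$ be the facet inequalities of a polytope for $Z$. Define a polyhedron in $\RR^m$ by
\[
\langle y,u_\rho\rangle+\sum_ib_{i\rho}s_i\ge\beta_\rho,\qquad s_i\ge0 .
\]
Call its compact face $\{s=0\}$ the base. The normal cones at the vertices of the base are the maximal cones of the fan of the total space of $E$.

The normal vectors $(u_\rho,b_{1\rho},b_{2\rho},\dots)$ and $(0,e_i)$ of these inequalities are all positive under one primitive linear form $\mu_1$, the sum of the last $\operatorname{rank}E$ coordinates. Extend $\mu_1$ to a basis $\mu_1,\dots,\mu_m$ of the dual lattice. For large $\kappa$, all members of the basis $\mu_1,\mu_2+\kappa\mu_1,\dots,\mu_m+\kappa\mu_1$ are positive on these vectors. Hence an element of $GL(m,\ZZ)$ moves all the normal vectors into the interior of any given smooth $m$-dimensional cone.

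Truncate vertices of the orthant $\RR^m_{\ge0}$ repeatedly, as for blow-ups at fixed points, until we have a polyhedron $P_0$ with distinct vertices $p_1,\dots,p_r$. Let $P_j$ be the polyhedron of $(Z_j,E_j)$, transformed so that its normal vectors are interior to the normal cone of $P_0$ at $p_j$. Translate $P_j$ by a rational vector so that its base is interior to the tangent cone of $P_0$ at $p_j$. Then shrink it towards $p_j$ by a small rational factor $\epsilon$.

The base of $P_j$ is now interior to $P_0$. Both this base and the set $P_0-P_j$ lie within distance $O(\epsilon)$ of $p_j$. So for small $\epsilon$, the polyhedron $P=P_0\cap P_1\cap\dots\cap P_r$ coincides with $P_j$ near the base of $P_j$.

The normal fan of $P$ thus contains the fan of each $E_j$, and it is a projective subdivision of the orthant. Its rays other than the coordinate axes are interior to the orthant, so no proper face of the orthant is subdivided. By Theorem 11.1.9 of \cite{CLS}, every fan has a smooth projective refinement containing all of its smooth cones. Such a refinement is the required hole. Each $Z_j$ is complete and invariant, so it lies over $0$.
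\end{proof}

\subsection{Holes over a curve}

\begin{lemma}\label{all}
Let $n\ge3$ and let $C$ be a curve of genus $g\ge2$. Then $I_n$ is generated as a semigroup by the following classes:
\begin{enumerate}
\item[(a)] $\delta(H)$, where $H$ is a hole of dimension $n$;
\item[(b)] $[C]\,\delta(H)$, where $H$ is a hole of dimension $n-1$;
\item[(c)] $\Delta(Z;L,\OO)$, where $Z$ is toric of dimension $n-2$ and $L$ is negative.
\end{enumerate}
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma \ref{semi}(2).

Let $G$ be the group generated by the classes (a). Let $Z$ be toric of dimension $n-2$, and let $L_i=\OO(-\sum b_{i\rho}D_\rho)$ for $i=1,2$. If all $b_{i\rho}>0$, Lemma \ref{cut} gives a hole containing $Z$ with normal bundle $L_1\oplus L_2$. Its blow-up along $Z$ is another hole, so $\Delta(Z;L_1,L_2)\in G$. By Lemma \ref{blow}, this class is a polynomial function of the $b_{i\rho}$. Newton's interpolation formula at $(1,\dots,1)$ expresses its value at any integer point as an integer combination of values at positive integer points. Hence $\Delta(Z;L_1,L_2)\in G$ for all $L_1,L_2$. By Lemma \ref{gen}, $G=I_n$.

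Every functional on $I_n$ extends to $\Omega_n$. Let $\varphi$ be a functional on $\Omega_n$ that is nonnegative on the classes (a), (b) and (c). It remains to show that $\varphi$ vanishes on $I_n$.

Suppose $n=3$. The numbers $(c_1^3,c_3)$ are coordinates on $I_3\otimes\RR$. The blow-up of a point gives $(-8,2)$ in (a) and $(g-1)(6,-2)$ in (b). The pair $(\CP^1,\OO(-2))$ gives $(-2,2)$ in (c). These vectors span the plane, and
\[
2(-8,2)+3(6,-2)+(-2,2)=0 .
\]
So $\varphi$ vanishes on all three, and hence on $I_3$.

Suppose $n\ge4$. Apply Lemma \ref{sign}(2), with $d=n-2$, to the values of $\varphi$ on the classes (c). It shows that $\varphi(\Delta(Z;L,\OO))$ is independent of $L$. By Lemma \ref{rigid}, $\varphi$ is a combination of the $h_p$. As $h_0=0$ on $I_n$, we may write
\[
\varphi|_{I_n}=\sum_{1\le i\le n/2}\lambda_i\gamma_i,\qquad \gamma_i=h_i-h_{i-1}.
\]
Take $Z=(S_m)^{i-1}\times\CP^{n-2i}$ in (c). The resulting class has $h=t\,h(Z)$. After division by $m^{i-1}$, this tends to $t^i+\dots+t^{n-i}$ as $m\to\infty$. Hence $\lambda_i\ge0$.

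Now put $d=n-1$ and $j=\lfloor d/2\rfloor-1$. Blow up the origin of $\CC^d$, and then a coordinate subspace $\CP^j$ of the exceptional divisor. This is a hole $H$, and by \eqref{hblow}
\[
h(\delta(H))=(t+\dots+t^{d-1})+(1+\dots+t^j)(t+\dots+t^{d-j-1}).
\]
Call the coefficients of this polynomial $\eta_i$, with $\eta_{-1}=0$. They satisfy $\eta_i=\eta_{d-i}$ and $0=\eta_0<\eta_1<\dots<\eta_{\lfloor d/2\rfloor}$. Therefore
\[
\gamma_i\big([C]\,\delta(H)\big)=(1-g)(\eta_i-\eta_{i-2})<0\qquad(1\le i\le n/2).
\]
Since $\varphi([C]\,\delta(H))\ge0$, every $\lambda_i$ is zero.
\end{proof}

\begin{theorem}\label{projthm}
Let $n\ge3$. Every class $a\in\Omega_n$ contains a connected smooth projective variety with an effective algebraic action of $(\CC^*)^{n-2}$. If $\td(a)<0$, it contains one with an effective algebraic action of $(\CC^*)^{n-1}$.
\end{theorem}

\begin{proof}
Put $k=\td(a)$. If $k<0$, let $C$ be a curve of genus $1-k$, and let $T=(\CC^*)^{n-1}$ act on $V=\CP^{n-1}$. If $k\ge0$, let $C$ and $C'$ be curves of genus $2$ and $k+1$, and let $T=(\CC^*)^{n-2}$ act on $V=C'\times\CP^{n-2}$. In both cases $C$ has genus at least two, $V$ has a fixed point with a chart, and $a-[C\times V]\in I_n$.

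Apply Lemma \ref{all} to a basis of $I_n$ and to its negative. We find that finitely many of the classes (a), (b) and (c) already generate $I_n$ as a semigroup. Let $(Z_j,L_j)$ be the pairs of type (c) that occur. By Lemma \ref{cut}, there is one hole $H_0$ of dimension $n-1$ that contains each $Z_j$ as an invariant divisor with normal bundle $L_j$. Write
\begin{equation}\label{target}
a-[C\times V]-[C]\,\delta(H_0)
\end{equation}
as a sum of the chosen generators, with repetitions allowed.

Insert into $V$, one after another, the holes belonging to the terms of type (b). Then insert $H_0$. Lemma \ref{insert} provides a chart at each step. Call the result $V'$. It contains invariant divisors $Z_j$ with normal bundles $L_j$, and it has a fixed point $v$ with a chart. The difference $a-[C\times V']$ is the sum of the terms of types (a) and (c).

Assign distinct points of $C$ to these remaining terms. For a term $\delta(H)$ assigned to $x\in C$, insert $H$ at $(x,v)$. The chart is the product of a local coordinate at $x$ with the chart at $v$. For a term $\Delta(Z_j;L_j,\OO)$ assigned to $x$, blow up $\{x\}\times Z_j$, whose normal bundle is $L_j\oplus\OO$.

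These operations are $T$-equivariant and preserve smoothness, connectedness and projectivity. They take place in different fibers over $C$, so their contributions add. The resulting variety has class $a$.
\end{proof}

\subsection{Sharpness}

\begin{lemma}\label{sharp}
Let $n\ge2$. For every integer $k\ge0$, there is a class in $\Omega_n$ with Todd genus $k$ that contains no connected smooth projective variety with an effective algebraic action of $(\CC^*)^{n-1}$. A class with Todd genus different from $1$ contains none with an effective algebraic action of $(\CC^*)^n$.
\end{lemma}

\begin{proof}
The second statement holds because toric varieties are rational.

Let $X$ carry an effective action of $(\CC^*)^{n-1}$, and suppose $\td(X)\ge0$. The fixed components are points and curves. The $n-1$ normal weights of a fixed curve $C$ are linearly independent, so they are all positive on some one-parameter subgroup. By the theorem of Bia{\l}ynicki-Birula \cite{BB}, the attracting set of $C$ is then an open subset of $X$ and a Zariski locally trivial affine space bundle over $C$. Thus $X$ is birational to $C\times\CP^{n-1}$, and $\td(C)=\td(X)\ge0$.

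It follows that every fixed component has nonnegative Euler characteristic, so $c_n[X]\ge0$. Let $H$ be the blow-up of the origin of $\CC^n$. The class $k[\CP^n]-m\,\delta(H)$ has Todd genus $k$ and $c_n=k(n+1)-m(n-1)$. This is negative for large $m$.
\end{proof}

Two finer questions are not answered here. We do not determine which multiples of a given class occur in Theorem \ref{rankn}. Nor do we describe which classes of nonnegative Todd genus contain a projective variety with an action of rank $n-1$.

\end{document}
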